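\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\VE}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Polynomial configurations without density increments]{Polynomial configurations in difference sets\\ without density increments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Difference sets, S\'ark\"ozy's theorem, van der Corput property}

\begin{abstract}
We give a short, self-contained proof of the theorem of Lyall and Magyar on polynomial configurations in difference sets. The proof uses one explicit weight, whose exponential sums have almost non-negative real part for every polynomial phase of bounded degree. Its only analytic input is a Weyl estimate with an arbitrary exponent. It also improves the density bound from a negative power of $\log N$ to a quasi-polynomial one.
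\end{abstract}
\maketitle

\setlength{\parskip}{3pt}

\section{Introduction}

\subsection{Background}
Lov\'asz asked whether a dense set of integers can avoid all square differences. The answer is no.

\begin{thmA}[Furstenberg \cite{Furst}, S\'ark\"ozy \cite{Sarkozy}]
If $A\subseteq[1,N]$ and $A-A$ contains no non-zero square, then $|A|=o(N)$.
\end{thmA}

\emph{Notation:} We write $[1,N]=\{1,\dots,N\}$ and $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. The M\"obius function is $\mu$, and $\omega(n)$ counts the distinct primes $p$ dividing $n$.

S\'ark\"ozy's quantitative bound was improved by Pintz, Steiger and Szemer\'edi \cite{PSS}, by Bloom and Maynard \cite{BM}, and by Green and Sawhney \cite{GS}, who reached $|A|\ll N\exp(-c\sqrt{\log N})$. Adajar et al.\ \cite{Adajar} extended the last method to intersective polynomials, and recent preprints \cite{OAI} claim power savings. These results concern a single polynomial. For several polynomials at once there is the following theorem.

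\begin{thmB}[Lyall and Magyar \cite{LM}]
Let $P_1,\dots,P_\ell\in\Z[d]$ vanish at $0$ and have maximal degree $k\geq2$. If $N\geq3$, $A\subseteq[1,N]$, and there is no $d\neq0$ with $\{P_1(d),\dots,P_\ell(d)\}\subseteq A-A$, then
\[\frac{|A|}{N}\leq C(P_1,\dots,P_\ell)\left(\frac{\log\log N}{\log N}\right)^{1/(\ell(k-1))}.\]
\end{thmB}

The proof in \cite{LM}, the only one we know for general $\ell$, lifts the problem to $\Z^k$ and iterates an $L^2$ density increment. Its exponent comes from a sharp estimate for Weyl sums, which rests on Weyl's inequality, Hua's bound for complete sums and van der Corput's lemma for oscillatory integrals. Our aim is a simpler proof.

\subsection{Statement of main results}
Let $P_1,\dots,P_\ell$ and $k$ be as in Theorem B, and put $\mathbf P=(P_1,\dots,P_\ell)$.

\begin{thm}\label{main}
If $A\subseteq[1,N]$ and there is no $d\geq1$ with $\{P_1(d),\dots,P_\ell(d)\}\subseteq A-A$, then
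\[\frac{|A|}{N}\leq C(\mathbf P)\exp\bigl(-(\log N)^{\kappa}/\ell\bigr),\]
where $\kappa>0$ depends only on $k$.
\end{thm}

This contains Theorem B, since $\exp(-(\log N)^\kappa)\ll_k 1/\log N$. It is a special case of a statement about subsets of $\Z^\ell$, which for $P_i(d)=d^i$ also contains the higher dimensional S\'ark\"ozy theorem of \cite{LM}.

\begin{thm}\label{high}
If $B\subseteq[1,N]^\ell$ and $\mathbf P(d)\notin B-B$ for every $d\geq1$, then
\[\frac{|B|}{N^\ell}\leq C(\mathbf P)\exp\bigl(-(\log N)^{\kappa}\bigr).\]
\end{thm}

We use no lifting, no density increment, no oscillatory integrals and no sharp bound for any exponential sum. The set $B$ enters only through one application of Parseval's identity. The one analytic input is a crude Weyl estimate, proved in the appendix, so the argument relies on no quoted result.

The strategy of bounding a set by means of an almost positive exponential sum is due to Kamae and Mend\`es France \cite{KMF} and Ruzsa \cite{Ruzsa}. Slijep\v cevi\'c \cite{Slij} and Nin\v cevi\'c and Slijep\v cevi\'c \cite{NS} carried it out for squares and odd polynomials, with non-negative weights and logarithmic bounds. Our average over scales adapts their averages over dilations. Signed weights built from Ramanujan sums were used by Green \cite{Green} for shifted primes.

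The closest work is that of Fan, Lott, Magyar, Matolcsi and Ruzsa \cite{cubes}, who obtain a power saving for cubes, using the fact that the complete sums are then real. Our weight is a close relative of theirs, and the cancellation at the start of Section \ref{pfrational} appears there for cubes. They also report a bound $N\exp(-c\sqrt{\log N\log\log N})$ for squares, obtained by Fan and Lott with the same strategy; we know that work only through \cite{cubes}. The idea of confining complex main terms to a sector appears in \cite{FL}. What we add is that the coefficients $n^{-\sigma}$, with $\sigma$ small, achieve this for all polynomial phases at once, given any power saving for complete sums.

\emph{Convention on constants:} From Section \ref{stage} on, $C$ and all implied constants depend only on $k$.

\section{Reduction to the key positivity proposition}

\subsection{Proof that Theorem \ref{high} implies Theorem \ref{main}}
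Take $B=A^\ell$. Then $\mathbf P(d)\in B-B$ exactly when every $P_i(d)$ lies in $A-A$, and $|B|=|A|^\ell$.\qed

\subsection{An almost positive exponential sum}
A \emph{phase} is a real polynomial $f(x)=\alpha_1x+\dots+\alpha_kx^k$. It is \emph{rational} if all the $\alpha_j$ are.

\begin{propn}\label{key}
There is $\kappa=\kappa(k)>0$ with the following property. For every sufficiently large $M$ there is $\nu:[1,M]\to\R$ such that the sum $F(f)=\sum_{d=1}^M\nu(d)e(f(d))$ satisfies $F(0)\geq1$ and
\[\re F(f)\geq-\exp\bigl(-(\log M)^{2\kappa}\bigr)\quad\text{for every phase $f$.}\]
\end{propn}

\subsection{Proof that Proposition \ref{key} implies Theorem \ref{high}}
We may assume that $N$ is large in terms of $\mathbf P$. Let $M=\lfloor N^{1/(2k)}\rfloor$ and $\delta=\exp(-(\log M)^{2\kappa})$. Then $\delta\leq\exp(-(\log N)^\kappa)$, and $|P_i(d)|\leq N$ for all $i$ and all $d\in[1,M]$. For such $d$, therefore, $\mathbf P(d)$ is not even congruent to an element of $B-B$ modulo $2N$.

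Let $\xi$ run over $\{0,\frac1{2N},\dots,\frac{2N-1}{2N}\}^\ell$ and put $\widehat B(\xi)=\sum_{b\in B}e(\xi\cdot b)$. By orthogonality,
\[\sum_\xi|\widehat B(\xi)|^2e(\xi\cdot\mathbf P(d))=0\quad(1\leq d\leq M),\qquad\sum_\xi|\widehat B(\xi)|^2=(2N)^\ell|B|.\]
Each $\xi\cdot\mathbf P$ is a phase, and these identities give
\[\sum_\xi|\widehat B(\xi)|^2\bigl(\re F(\xi\cdot\mathbf P)+\delta\bigr)=\delta(2N)^\ell|B|.\]
Every term on the left is non-negative, and the term $\xi=0$ is at least $|B|^2$. Hence $|B|\leq\delta(2N)^\ell$.\qed

\section{Setting the stage for the proof of Proposition \ref{key}}\label{stage}

\subsection{Estimates for Weyl sums}
The following standard fact is proved in Appendix \ref{app}. The value of $K$ affects only the value of $\kappa$.

\begin{lem}\label{weyl}
There is $K=K(k)\geq1$ with the following property. Let $0<\eta\leq1/2$, let $I\subseteq[1,L]$ be an arithmetic progression, and let $f$ be a phase with $|\sum_{x\in I}e(f(x))|\geq\eta L$. Then some positive integer $v\leq\eta^{-K}$ satisfies $\|v\alpha_j\|\leq\eta^{-K}L^{-j}$ for $1\leq j\leq k$.
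\end{lem}

Put $\lambda=1/(3K)$. The \emph{level} of a rational phase $f$ is the least positive integer $q$ with $f(qx)\in\Z[x]$. Let $g(s)$ be the mean value of the periodic function $x\mapsto e(f(sx))$ on $\Z$, so that $g(q)=1$.

\begin{lem}\label{complete}
We have $g(s)=g(\gcd(s,q))$ for all $s\geq1$, and $|g(q/u)|\leq2u^{-3\lambda}$ for all $u\mid q$.
\end{lem}

\begin{proof}
Let $q=ru$. The coefficients of $f(rx)$ lie in $u^{-k}\Z$, so $e(f(rx))$ has period $u^k$. If $r=\gcd(s,q)$, then multiplication by $s/r$ permutes the residues modulo $u^k$, and so $g(s)=g(r)$.

For the bound, suppose that $\eta=|g(r)|/2>0$. Apply Lemma \ref{weyl} to $f(rx)$ on $[1,L]$, where $L$ is a multiple of $u^k$ exceeding $\eta^{-K}u^k$. It gives $v\leq\eta^{-K}$ with $\|vr^j\alpha_j\|<u^{-k}$, hence $vr^j\alpha_j\in\Z$, for every $j$. Thus $f(rvx)\in\Z[x]$, and the minimality of $q$ gives $u\leq v\leq\eta^{-K}$.
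\end{proof}

\subsection{The weight}
Let $M$ be large, and put
\[\sigma=(\log M)^{-\lambda/3},\qquad R=\exp(\sigma^{-2/\lambda}),\qquad\VE=\exp(-\sigma^{-\lambda}/2).\]
Thus $\sigma$ is as small as we please, and $\VE\geq1/R$. Define
\begin{equation}\label{w}
w(d)=\sum_{n\leq R}n^{-\sigma}\sum_{s\mid n}\mu(n/s)\,s\,1_{s\mid d},\qquad S_L(f)=\frac1L\sum_{d=1}^Lw(d)e(f(d)).
\end{equation}
The double sum defining $w$ has at most $R^2$ terms. Informally, $w$ picks a random multiple of $s$, where $s\leq R$ follows a signed distribution under which each $n\leq R$ divides $s$ with probability $n^{-\sigma}$.

If $f$ is rational, then $s1_{s\mid d}\,e(f(d))$ has mean value $g(s)$. So $w(d)e(f(d))$ has mean value
\begin{equation}\label{T}
T(f)=\sum_{n\leq R}n^{-\sigma}\sum_{s\mid n}\mu(n/s)g(s),
\end{equation}
and in particular $T(0)=1$. Suppose that the coefficients of $f$ lie in $v^{-1}\Z$. Then $s1_{s\mid d}\,e(f(d))-g(s)$ has period $sv$ and mean zero, and its absolute values sum to at most $2sv$ over a period. Hence, for all $Y\geq1$,
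\begin{equation}\label{partial}
\Bigl|\sum_{d=1}^Y\bigl(w(d)e(f(d))-T(f)\bigr)\Bigr|\leq2R^3v.
\end{equation}

\section{The proof of Proposition \ref{key}}

We need two lemmas. The first says that $T(f)$ is either negligible or lies in a sector about the positive real axis.

\begin{lem}\label{rational}
Every rational phase $f$ satisfies $|T(f)|\leq2$ and $2\re T(f)\geq|T(f)|-6\VE$.
\end{lem}

The second says that if $S_L(f)$ is not negligible, then a single value of $T$ bounds it and approximates all much shorter sums. Put $D=\lceil R^{8K+5}\rceil$.

\begin{lem}\label{scales}
If $L\geq D$ and $|S_L(f)|\geq\VE$, then there is a rational phase $f_0$ such that
\[|S_L(f)|\leq|T(f_0)|+\VE\qquad\text{and}\qquad|S_Y(f)-T(f_0)|\leq\VE\quad(D\leq Y\leq L/D).\]
\end{lem}

Assuming these, let $m=\lceil1/\sigma\rceil$, so that $(2/3)^m\leq\VE$. Let $L_i=D^{m+1-i}$ and define
\[F(f)=\sum_{i=0}^m(2/3)^iS_{L_i}(f).\]
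Since $\log L_0\leq C\sigma^{-1-2/\lambda}\leq\sigma^{-3/\lambda}=\log M$, this has the form required in Proposition \ref{key}. By \eqref{partial}, each $S_{L_i}(0)$ is at least $1-\VE$, so $F(0)\geq1$.

Let $f$ be any phase. If $|S_{L_i}(f)|<\VE$ for all $i$, then $|F(f)|\leq3\VE$. Otherwise let $j$ be the least index with $|S_{L_j}(f)|\geq\VE$. Apply Lemma \ref{scales} with $L=L_j$, and write $T=T(f_0)$. Then, using Lemma \ref{rational} in the last step,
\begin{align*}
\re F(f)&\geq-(2/3)^j|T|+\sum_{j<i\leq m}(2/3)^i\re T-3\VE\\
&=(2/3)^j\bigl(2\re T-|T|\bigr)-2(2/3)^m\re T-3\VE\ \geq\ -13\VE.
\end{align*}
As $\VE=\exp(-\frac12(\log M)^{\lambda^2/3})$, Proposition \ref{key} follows with $\kappa=\lambda^2/8$.\qed

\subsection{Proof of Lemma \ref{rational}}\label{pfrational}
Let $q$ be the level of $f$, and write $T=T(f)$. If $n\nmid q$, then some prime $p$ divides $n$ to a higher power than it divides $q$. For $t\mid n$ with $p\nmid t$ we then have $\gcd(n/t,q)=\gcd(n/(pt),q)$. By Lemma \ref{complete}, the terms of $\sum_{t\mid n}\mu(t)g(n/t)$ cancel in pairs. So only divisors $n$ of $q$ contribute to \eqref{T}. Substituting $s=q/u$ and $n=st$, we get
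\begin{equation}\label{expand}
q^\sigma T=\sum_{u\mid q}g(q/u)\,u^\sigma b(u),\qquad b(u)=\sum_{\substack{t\mid u\\ t\leq Ru/q}}\mu(t)t^{-\sigma}.
\end{equation}
The term $u=1$ equals $1_{q\leq R}$.

If $q\leq R$, then $b(u)=\prod_{p\mid u}(1-p^{-\sigma})$, and $0\leq1-p^{-\sigma}\leq\sigma\log p\leq(\sigma/\lambda)p^\lambda$. For any $q$ we have $|b(u)|\leq2^{\omega(u)}$. Thus
\[|b(u)|\leq\rho^{\omega(u)}u^\lambda,\qquad\text{where }\rho=\begin{cases}\sigma/\lambda&\text{if }q\leq R,\\ 2&\text{if }q>R.\end{cases}\]
By Lemma \ref{complete}, and since $\sigma\leq\lambda$, each term of \eqref{expand} has modulus at most $2\rho^{\omega(u)}u^{-\lambda}$. Also
\[\sum_{u\mid q}\rho^{\omega(u)}u^{-\lambda}\leq\prod_{p\mid q}\Bigl(1+\frac{\rho}{p^\lambda-1}\Bigr)\leq e^Z,\qquad Z=C\rho(\log q)^{1-\lambda},\]
because $\sum_{p\mid q}p^{-\lambda}\leq\sum_{1\leq i\leq\log_2q}i^{-\lambda}\leq C(\log q)^{1-\lambda}$. Therefore
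\[\bigl|q^\sigma T-1_{q\leq R}\bigr|\leq2(e^Z-1).\]

Suppose that $\log q\leq\sigma^{-1-\lambda}$. Then $q\leq R$ and $Z=O(\sigma^{\lambda^2})$, so $|q^\sigma T-1|\leq1/3$. This gives $|T|\leq4/3$ and $2\re T\geq|T|$.

Suppose instead that $\log q>\sigma^{-1-\lambda}$. The ratio $Z/(\sigma\log q)=C\rho\,\sigma^{-1}(\log q)^{-\lambda}$ is $O(\sigma^\lambda)$ if $q\leq R$, and $O(\sigma)$ if $q>R$. In both cases it is at most $1/2$, so
\[|T|\leq2q^{-\sigma}e^Z\leq2q^{-\sigma/2}\leq2\VE,\]
and both assertions follow.\qed

\subsection{Proof of Lemma \ref{scales}}
By \eqref{w} and $\VE\geq1/R$, some $s\leq R$ satisfies
\[\Bigl|\sum_{d\leq L,\ s\mid d}e(f(d))\Bigr|\geq R^{-4}L.\]
Put $H=R^{4K}$. By Lemma \ref{weyl} we can write $f=f_0+f_1$, where $f_0$ is a phase with coefficients in $v^{-1}\Z$ for some $v\leq H$, and the coefficient of $x^j$ in $f_1$ is at most $HL^{-j}$ in absolute value. In particular $f_1'(x)=O(H/L)$ for $0\leq x\leq L$. Partial summation and \eqref{partial}, applied to $f_0$, give
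\[S_Y(f)=T(f_0)\cdot\frac1Y\sum_{d=1}^Ye(f_1(d))+O\Bigl(\frac{R^3H^2}{Y}\Bigr)\qquad(1\leq Y\leq L).\]
For $Y\geq D$ the error term is $O(R^{-2})$. The average of $e(f_1(d))$ has modulus at most $1$. For $Y\leq L/D$ it equals $1+O(H/D)=1+O(R^{-2})$, since $f_1(0)=0$. As $|T(f_0)|\leq2$ and $\VE\geq1/R$, both assertions follow.\qed

\appendix
\section{The Weyl sum estimate}\label{app}

We prove Lemma \ref{weyl} by the classical method of Weyl and Vinogradov; compare \cite[Sections 3 and 4]{GT}. Write $X\lesssim Y$ for $X\leq\eta^{-C}Y$. If $L\lesssim1$, then $v=1$ works, so we may assume that $L$ exceeds any fixed power of $1/\eta$. We use induction on $k$.

If $k=1$, take $v$ to be the step of $I$. Then $v\leq2/\eta$ because $|I|\geq\eta L\geq2$, and summing the geometric series gives $\|v\alpha_1\|\leq1/(2\eta L)$. Now let $k\geq2$.

\subsection{The leading coefficient}
Squaring the hypothesis gives
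\[\eta^2L^2\leq L+2\sum_{h=1}^L\Bigl|\sum_{x\in I\cap(I-h)}e\bigl(f(x+h)-f(x)-f(h)\bigr)\Bigr|.\]
So the inner sum has modulus at least $\eta^2L/8$ for at least $\eta^2L/8$ values of $h$. It runs over a progression, and its phase has degree at most $k-1$, with $kh\alpha_k$ as the coefficient of $x^{k-1}$. By induction and the pigeonhole principle, there are $v_1\lesssim1$ and $E\subseteq[1,L]$ such that $\theta=v_1k\alpha_k$ satisfies
\[\|h\theta\|\leq\gamma\quad(h\in E),\qquad\text{where }|E|=\tau L,\quad\tau\gtrsim1,\quad0<\gamma\lesssim L^{1-k}.\]
Since $L$ is large, $\tau L\geq2$ and $\gamma\leq\tau/8$. Two elements of $E$ differ by some positive $r\leq2/\tau$, and then $\zeta=\|r\theta\|\leq2\gamma$.

Suppose that $\zeta>0$. Some residue class modulo $r$ contains at least $\tau L/r$ elements of $E$. As $h$ runs through this class in $[1,L]$, the numbers $h\theta$ agree modulo $1$ with a real progression of step $\pm\zeta$ and diameter at most $\zeta L/r$. That progression comes within $\gamma$ of at most $\zeta L/r+2$ integers, and has at most $2\gamma/\zeta+1\leq4\gamma/\zeta$ terms within $\gamma$ of each. Hence
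\[\frac{\tau L}{r}\leq\frac{4\gamma L}{r}+\frac{8\gamma}{\zeta}\leq\frac{\tau L}{2r}+\frac{8\gamma}{\zeta}.\]
Thus $\zeta\leq16\gamma r/(\tau L)\lesssim L^{-k}$, and this also holds if $\zeta=0$. So $v_2=rv_1k\lesssim1$ satisfies $\|v_2\alpha_k\|\lesssim L^{-k}$.

\subsection{The remaining coefficients}
Write $\alpha_k=a/v_2+\beta$ with $a\in\Z$ and $|\beta|\lesssim L^{-k}$. By splitting into residue classes modulo $v_2$ and into short intervals, we can partition $I$ into $\lesssim1$ progressions $J$, on each of which $e(\alpha_kx^k)$ varies by at most $\eta/2$. Then
\[\sum_J\Bigl|\sum_{x\in J}e\bigl(f(x)-\alpha_kx^k\bigr)\Bigr|\geq\frac{\eta L}2,\]
so one of the inner sums has modulus $\gtrsim L$. By induction there is $v_3\lesssim1$ with $\|v_3\alpha_j\|\lesssim L^{-j}$ for all $j<k$. Take $v=v_2v_3$.\qed

\begin{thebibliography}{99}

\bibitem{Adajar}
{\sc C. F. E. Adajar, R. Agrawal, M. R. Choudhuri, C. Y. Chuah, S. Fan, S. Hegde, A. Lott, K. Nandakumar and N. R. Ponagandla}, {\em Extensions of the Furstenberg--S\'ark\"ozy theorem via the arithmetic level-$d$ inequality}, arXiv:2605.16216.

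\bibitem{BM}
{\sc T. F. Bloom and J. Maynard}, {\em A new upper bound for sets with no square differences}, Compos. Math. 158 (2022), 1777--1798.

\bibitem{FL}
{\sc S. Fan and A. Lott}, {\em The van der Corput property for sums of two squares}, arXiv:2606.29185.

\bibitem{cubes}
{\sc S. Fan, A. Lott, \'A. Magyar, M. Matolcsi and I. Z. Ruzsa}, {\em On the van der Corput property for cubes}, arXiv:2611.05267.

\bibitem{Furst}
{\sc H. Furstenberg}, {\em Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977), 204--256.

\bibitem{Green}
{\sc B. Green}, {\em On S\'ark\"ozy's theorem for shifted primes}, J. Amer. Math. Soc. 37 (2024); arXiv:2206.08001.

\bibitem{GS}
{\sc B. Green and M. Sawhney}, {\em New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.

\bibitem{GT}
{\sc B. Green and T. Tao}, {\em The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.

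\bibitem{KMF}
{\sc T. Kamae and M. Mend\`es France}, {\em Van der Corput's difference theorem}, Israel J. Math. 31 (1978), 335--342.

\bibitem{LM}
{\sc N. Lyall and \'A. Magyar}, {\em Polynomial configurations in difference sets}, J. Number Theory 129 (2009), 439--450; revised version, arXiv, March 2009.

\bibitem{NS}
{\sc M. Nin\v cevi\'c and S. Slijep\v cevi\'c}, {\em Positive exponential sums and odd polynomials}, arXiv:1301.3655.

\bibitem{OAI}
{\sc OpenAI}, {\em A power saving for square-difference-free sets}, and {\em A power saving for intersective polynomial differences with an exponent depending only on the degree}, preprints, 2026, github.com/openai/math.

\bibitem{PSS}
{\sc J. Pintz, W. L. Steiger and E. Szemer\'edi}, {\em On sets of natural numbers whose difference set contains no squares}, J. London Math. Soc. 37 (1988), 219--231.

\bibitem{Ruzsa}
{\sc I. Z. Ruzsa}, {\em Connections between the uniform distribution of a sequence and its differences}, in Topics in Classical Number Theory, North-Holland, 1984.

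\bibitem{Sarkozy}
{\sc A. S\'ark\"ozy}, {\em On difference sets of sequences of integers I}, Acta Math. Acad. Sci. Hungar. 31 (1978), 125--149.

\bibitem{Slij}
{\sc S. Slijep\v cevi\'c}, {\em On van der Corput property of squares}, Glas. Mat. 45 (2010), no. 2; arXiv:1003.3780.

\end{thebibliography}
\end{document}
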